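# The singular set of $\mathcal A$-quasiconvex minimizers: a dimension bound and its optimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Raiță proved that minimizers of strongly $\mathcal A$-quasiconvex integrals are Hölder continuous outside a closed null set. Under weaker hypotheses we show that this set has Hausdorff dimension strictly less than $n$, for every constant rank operator and every $1<p<\infty$. For $p<2$ this is new even for gradients. We also show that no bound below $n$ holds independently of the ellipticity ratio: for every $d\in(n-2,n)$, some smooth strongly polyconvex integrand on $\mathbb R^{32\times n}$ has a Lipschitz minimizer whose singular set has dimension $d$.

## 1. Results

### Setting

Let $n\ge2$, $1<p<\infty$, and let $\Omega\subset\mathbb R^n$ be open. Let $\mathbb U,\mathbb V,\mathbb W$ be Euclidean spaces. Let $\mathcal B$ (from $\mathbb U$ to $\mathbb V$) and $\mathcal A$ (from $\mathbb V$ to $\mathbb W$) be homogeneous constant coefficient operators of constant rank and of orders $k,l\ge1$, with
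$$\ker\mathcal A(\xi)=\operatorname{im}\mathcal B(\xi)\qquad(\xi\in\mathbb R^n\setminus\{0\}).\tag{1.1}$$
By [R], applied to an operator or to its adjoint, every constant rank operator occurs as either member of such a pair.

Write $\langle z\rangle=(1+|z|^2)^{1/2}$ and $V_p(z)=\langle z\rangle^{(p-2)/2}z$. For $f:\Omega\times\mathbb V\to\mathbb R$, constants $L,\ell>0$ and $\beta\in(0,1]$, consider these conditions.

**(F1)** The functions $f,\partial_zf,\partial_z^2f$ are continuous, $|f(x,z)|\le L\langle z\rangle^p$, and
$$|\partial_zf(x,z)-\partial_zf(y,z)|\le L|x-y|^\beta\langle z\rangle^{p-1}.$$

**(F2)** $|\partial_z^2f(x,z)|\le L\langle z\rangle^{p-2}$.

**(F3)** For all $x_0\in\Omega$, $z\in\mathbb V$ and $\phi\in C_c^\infty(\mathbb R^n,\mathbb U)$,
$$\int\big[f(x_0,z+\mathcal B\phi)-f(x_0,z)\big]\ge\ell\int(1+|z|^2+|\mathcal B\phi|^2)^{\frac{p-2}2}|\mathcal B\phi|^2 .$$

A *local minimizer* is a field $v\in L^p_{\rm loc}(\Omega,\mathbb V)$ with $\mathcal Av=0$ such that
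$$\int\big[f(x,v+\mathcal B\phi)-f(x,v)\big]\ge0\qquad\text{for all }\phi\in C_c^\infty(\Omega,\mathbb U).$$
Its *singular set* $\Sigma(v)$ consists of the points of $\Omega$ with no neighbourhood on which $v$ has a continuous representative. It is relatively closed. The generalized minimizers of both problems in [LR], for $\mathcal A$-free fields and for $\mathcal B$-gradients, are local minimizers in this sense.

### Previous results

Li and Raiță [LR, Theorem A] assume (F1) with $\beta=1$, (F2), strong $\mathcal A$-quasiconvexity (which implies (F3)), and that the wave cone of $\mathcal A$ spans $\mathbb V$. They prove that $|\Sigma(v)|=0$, that $v$ is locally $C^{0,\alpha}$ off $\Sigma(v)$ for all $\alpha<1$, and that $v\in L^{p+\sigma}_{\rm loc}$ for some $\sigma>0$. Their Theorem B gives these conclusions for $v=\mathcal Bu$ without (F2). These results extend [E, AF, CFM, CG]. Irving, Li and Raiță [ILR] treat linear growth and list the singular set among the topics for further study.

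Dimension bounds for quasiconvex integrals were known for gradients. Kristensen and Mingione [KM] proved $\dim_{\mathcal H}\Sigma<n$ for Lipschitz minimizers. De Filippis, Kristensen, Mingione and Strong [DKMS] removed the Lipschitz assumption for $p\ge2$, under (F2). They also allow the integrand to depend on $u$, which we do not.

In the other direction, Guerra and Tione [GT] constructed a minimizer $\mathbb R^2\to\mathbb R^6$ of a smooth strongly polyconvex integral with one singular point. This gives singular sets of dimension $n-2$. They record as a long-standing problem whether the bound of [KM] can be improved. The range between $n-2$ and $n$ remained open.

### New results

**Theorem 1.** *Assume (F1)–(F3). There is $s\in(0,1)$, depending only on $\mathcal A,\mathcal B,p,\beta,L/\ell$, such that every local minimizer satisfies*
$$V_p(v)\in W^{s,2}_{\rm loc}(\Omega),\qquad \dim_{\mathcal H}\Sigma(v)\le n-2s .$$
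*Moreover $v\in L^{np/(n-2s)}_{\rm loc}(\Omega)$, and $v\in C^{0,\alpha}_{\rm loc}(\Omega\setminus\Sigma(v))$ for all $\alpha<\beta$.*

This contains [LR, Theorem A]. It adds fractional differentiability and the dimension bound, needs no spanning condition, and allows Hölder dependence on $x$.

The next two theorems concern $\mathcal B=D$ and $\mathcal A=\operatorname{curl}$ on $\mathbb V=\mathbb R^{32\times n}$. The domain $\Omega$ is the product of a disc and $(0,1)^{n-2}$.

**Theorem 2.** *Let $n\ge2$, $1<p<\infty$ and $n-2<d<n$. There are an autonomous integrand $f\in C^\infty(\mathbb R^{32\times n})$ satisfying (F1)–(F3) and a Lipschitz map $u:\Omega\to\mathbb R^{32}$ such that*
$$f\ge0,\qquad f(Du)=0\ \text{a.e.},\qquad \dim_{\mathcal H}\Sigma(Du)=d .$$
*In particular $u$ is an absolute minimizer. For $p=2$ one can take $f$ strongly polyconvex and equal to $|Z|^2+\mathrm{const}$ outside a compact set.*

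Here *strongly polyconvex* means that $f-\varepsilon|Z|^2$ is a convex function of the minors of $Z$ for some $\varepsilon>0$. Thus the codimension in Theorem 1, in [KM] and in [DKMS] cannot be bounded below in terms of the dimensions and $p$ alone. We have not tried to minimize the number 32.

**Theorem 3.** *Let $p=2$ and $\beta=1$. There is $f\in C^\infty(\Omega\times\mathbb R^{32\times n})$ satisfying (F1) and (F3) that has a Lipschitz absolute minimizer $u$ with $\dim_{\mathcal H}\Sigma(Du)=n$.*

So (F2) cannot be dropped from Theorem 1, and the hypotheses of [LR, Theorem B] do not imply $\dim_{\mathcal H}\Sigma<n$. In this example the singular set consists of pieces of increasing dimension that accumulate at $\partial\Omega$.

### Methods

Like [DKMS], we obtain fractional differentiability by using a Caccioppoli inequality across scales. In place of Dorronsoro's theorem we use an exact identity for the gap in Jensen's inequality. It holds for all $p>1$ and does not involve a potential.

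Like [GT], we make the counterexample take its gradient in a compact zero set of the integrand, and we extend the integrand using polyaffine supports. The new ingredient is the construction of this set in Section 5.

## 2. A Caccioppoli inequality

In Sections 2–4 we assume (F1)–(F3), normalize $\ell=1$, and fix a local minimizer $v$. Unless stated otherwise, constants depend only on the data in Theorem 1.

Let $Q_r(x)$ be the open cube with centre $x$ and side $r$. We write $\tau Q$ for concentric dilates and $(w)_Q$ for means. For a cube of side $r$, define the weak norm
$$[w]_Q=\sup\big\{|(\psi w)_Q|:\ \psi\in C^1(\overline Q),\ |\psi|+r|D\psi|\le1\big\}\le(|w|)_Q .$$

For $A\in\mathbb V$ we use the convex shifted function (cf. [DE])
$$\varphi_A(t)=\int_0^t(\langle A\rangle+\tau)^{p-2}\tau\,d\tau ,$$
and write $\varphi_A(z)=\varphi_A(|z|)$ for vectors. Directly from the definition,
$$\varphi_A(t)\simeq t\varphi_A'(t),\qquad \varphi_A'(\lambda t)\le\max\{\lambda,\lambda^{p-1}\}\varphi_A'(t)\quad(\lambda>0).$$
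These give $\varphi_A(\lambda t)\le\max\{\lambda^2,\lambda^p\}\varphi_A(t)$ and Young's inequalities
$$\varphi_A'(a)b\le\delta\varphi_A(a)+C_\delta\varphi_A(b),\qquad \varphi_A'(a)b\le C_\delta\varphi_A(a)+\delta\varphi_A(b).\tag{2.1}$$

Put $\Phi(z)=\langle z\rangle^p$. We use the standard equivalences (see [G, Lemma 8.3] and [DE])
$$\int_0^1\langle A+tz\rangle^{p-2}dt\simeq(\langle A\rangle+|z|)^{p-2},$$
$$\varphi_A(z)\simeq|V_p(A+z)-V_p(A)|^2\simeq\Phi(A+z)-\Phi(A)-D\Phi(A)\cdot z.\tag{2.2}$$
By (F2) and (F3), the shifted integrand $g(z)=f(x_0,A+z)-f(x_0,A)-\partial_zf(x_0,A)\cdot z$ satisfies
$$g(0)=0,\qquad|Dg(z)|\le C\varphi_A'(|z|),\qquad\int g(\mathcal B\phi)\ge c\int\varphi_A(\mathcal B\phi).\tag{2.3}$$
All these constants are independent of $A$. By mollification, (2.3) and minimality extend to compactly supported distributions $\phi$ with $\mathcal B\phi\in L^p$.

Define the excess by
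$$e(Q)=(\Phi(v))_Q-\Phi((v)_Q).$$
By (2.2) and the convexity of $\Phi$,
$$e(Q)\simeq\big(\varphi_{(v)_Q}(v-(v)_Q)\big)_Q,\qquad e(Q)\le C\big(\varphi_A(v-A)\big)_Q\quad\text{for all }A.\tag{2.4}$$
Since $V_p$ is bijective, we may choose $A$ with $V_p(A)=(V_p(v))_Q$. It follows that
$$e(Q)\simeq|Q|^{-2}\iint_{Q\times Q}|V_p(v(y))-V_p(v(y'))|^2\,dy\,dy'.\tag{2.5}$$

**Lemma 4.** *Let $Q=Q_1(0)$ and $\eta\in C_c^\infty(Q)$. If $w\in L^p(Q,\mathbb V)$ and $\mathcal Aw=0$, there is a distribution $\phi$ supported in $\operatorname{spt}\eta$ with $\mathcal B\phi=\eta w+Rw$, where*
$$\int_Q\varphi_A(Rw)\le\delta\int_Q\varphi_A(w)+C_{\delta,\eta}\,\varphi_A([w]_Q)\qquad\text{for all }\delta>0,\ A\in\mathbb V .$$

*Proof.* Take an even function $\theta\in C_c^\infty(\mathbb R^n,[0,1])$ equal to $1$ near $0$. By the constant rank condition, the Moore–Penrose inverses $\mathcal B(\xi)^\dagger$ and $\mathcal A(\xi)^\dagger$ are smooth off the origin and homogeneous of degrees $-k$ and $-l$. Let $P$ and $P'$ be the Fourier multipliers with symbols $(1-\theta)i^{-k}\mathcal B(\xi)^\dagger$ and $(1-\theta)i^{-l}\mathcal A(\xi)^\dagger$. They preserve real fields, and (1.1) gives
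$$\mathrm{Id}=\mathcal BP+P'\mathcal A+\theta(D).$$

Take $\tilde\eta\in C_c^\infty(Q)$ equal to $1$ on $\operatorname{spt}\eta$, and set $\phi=\eta P(\tilde\eta w)$. Since $\mathcal A(\tilde\eta w)=[\mathcal A,\tilde\eta]w$, we have $\mathcal B\phi=\eta w+Rw$ with
$$R=[\mathcal B,\eta]P\tilde\eta-\eta P'[\mathcal A,\tilde\eta]-\eta\,\theta(D)\tilde\eta .$$
This is a pseudodifferential operator of order $-1$. It is therefore given by a kernel that is smooth off the diagonal and bounded by $C_\eta|x-y|^{1-n}$ [S, Ch. VI, §4].

Split the kernel using $\theta((x-y)/t)$ with $t$ small. The near part $R_1$ is dominated by convolution with a function of integral at most $C_\eta t\le1$. Jensen's inequality gives $\int\varphi_A(R_1w)\le C_\eta t\int\varphi_A(w)$. The far part $R_2$ has a smooth kernel, so $|R_2w|\le C_{t,\eta}[w]_Q$. Now choose $t$ small in terms of $\delta$. ∎

**Proposition 5.** *There is $r_0\in(0,1]$ with the following property. If $Q=Q_r(x_0)\Subset\Omega$, $r\le r_0$, $A\in\mathbb V$, $w=v-A$ and $\varepsilon>0$, then*
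$$(\varphi_A(w))_{Q/2}\le\varepsilon\,(\varphi_A(w))_Q+C_\varepsilon\,\varphi_A([w]_Q)+Cr^{2\beta}\langle A\rangle^p .\tag{2.6}$$

*Proof.* Write $\varphi=\varphi_A$. Take concentric cubes $Q/2=Q^0\Subset\dots\Subset Q^J=Q$ with equally spaced sides. For some $j<J$,
$$\int_{Q^{j+1}\setminus Q^j}\varphi(w)\le\frac1J\int_Q\varphi(w).\tag{2.7}$$
Let $\eta\in C_c^\infty(Q^{j+1},[0,1])$ equal $1$ on $Q^j$. After rescaling we can take it from a fixed list of $J$ cutoffs. Lemma 4, rescaled, gives $\psi=\mathcal B\phi=\eta w+Rw$. Put $\zeta=w-\psi$ and $m=|\psi|+|\zeta|$. The integrals below are over $Q^{j+1}$.

Compare $v=A+w$ with $v-\psi=A+\zeta$. Minimality, (F1) and $\int\psi=0$ give
$$\int[g(w)-g(\zeta)]\le Cr^\beta\int(\langle A\rangle+m)^{p-1}m .$$
By (2.3), $|g(\psi)-g(w)+g(\zeta)|\le C\varphi'(m)|\zeta|$. Hence
$$c\int\varphi(\psi)\le\int g(\psi)\le C\int\varphi'(m)|\zeta|+Cr^\beta\int(\langle A\rangle+m)^{p-1}m .$$
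Separating the cases $m\le\langle A\rangle$ and $m>\langle A\rangle$, we find
$$r^\beta(\langle A\rangle+m)^{p-1}\le C\varphi'(r^\beta\langle A\rangle)+Cr^\beta\varphi'(m).$$
Also $\varphi(r^\beta\langle A\rangle)\simeq r^{2\beta}\langle A\rangle^p$ and $\varphi(m)\le C\varphi(\psi)+C\varphi(\zeta)$. So (2.1) yields
$$\int\varphi(m)\le\Big(\frac14+Cr^\beta\Big)\int\varphi(m)+C\int\varphi(\zeta)+Cr^{2\beta}\langle A\rangle^p|Q|,$$
with $C$ independent of $J$. Choose $r_0$ with $Cr_0^\beta\le1/4$ and absorb the first term.

Finally, $|w|\le m$ and $\zeta=(1-\eta)w-Rw$. So (2.6) follows from (2.7) and Lemma 4 by taking $J$ large and $\delta$ small. ∎

## 3. Fractional differentiability

**Proposition 6.** *There is $s\in(0,1)$ such that, for concentric cubes $Q_\rho\subset Q_{4\rho}\Subset\Omega$ with $\rho\le r_0$,*
$$[V_p(v)]^2_{W^{s,2}(Q_\rho)}\le C\rho^{-2s}\int_{Q_{4\rho}}\Phi(v).$$

*Proof.* Let $Q=Q_r(x)\Subset\Omega$ with $r\le r_0$, and put $A=(v)_Q$. Divide $Q$ into $M^n$ congruent cubes $Q'$ and set $e_M(Q)=M^{-n}\sum e(Q')$. The means $(v)_{Q'}$ average to $A$, so (2.2) gives
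$$e(Q)-e_M(Q)=M^{-n}\sum\Phi((v)_{Q'})-\Phi(A)\simeq M^{-n}\sum\varphi_A\big((v)_{Q'}-A\big).\tag{3.1}$$
In particular $e_M(Q)\le e(Q)$ for every cube and every $M$.

Replacing a test function by its value at the centre of each $Q'$ shows that
$$[v-A]_Q\le M^{-n}\sum|(v)_{Q'}-A|+\frac{\sqrt n}M\,(|v-A|)_Q .$$
By Jensen's inequality, (2.4) and (3.1),
$$\varphi_A([v-A]_Q)\le C\big(e(Q)-e_M(Q)\big)+CM^{-1}e(Q).$$
Insert this in (2.6) and use (2.4). Fix first $\varepsilon$ small, and then $M$ large and even. We obtain
$$e(Q/2)\le\tfrac12e(Q)+C_0\big(e(Q)-e_M(Q)\big)+Cr^{2\beta}(\Phi(v))_Q .$$
Since $e_{M/2}(Q/2)\le e(Q/2)$, it follows that
$$e_{M/2}(Q/2)+C_0\,e_M(Q)\le\big(C_0+\tfrac12\big)e(Q)+Cr^{2\beta}(\Phi(v))_Q .\tag{3.2}$$

Put $I=\int_{Q_{4\rho}}\Phi(v)$ and
$$\mathcal I(r)=\int_{Q_{\rho+2r}}e(Q_r(x))\,dx\le I\qquad(0<r\le\rho).$$
Both $e_{M/2}(Q/2)$ and $e_M(Q)$ are averages of terms $e(Q_{r/M}(x+h))$, where the shifts $h$ do not depend on $x$ and satisfy $|h|_\infty\le r/2$. For such $h$ we have $Q_{\rho+2r}+h\supset Q_{\rho+2r/M}$. Integrating (3.2) over $x\in Q_{\rho+2r}$ therefore gives
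$$\mathcal I(r/M)\le\vartheta\,\mathcal I(r)+Cr^{2\beta}I,\qquad\vartheta=\frac{C_0+1/2}{C_0+1}<1 .$$
Choose $s_1\in(0,\beta)$ with $\vartheta M^{2s_1}<1$. Iteration gives $\mathcal I(r)\le C(r/\rho)^{2s_1}I$.

Two points $y,y'\in Q_\rho$ with $|y-y'|\le r/2$ both lie in $Q_r(x)$ for a set of centres $x\in Q_{\rho+2r}$ of measure at least $(r/2)^n$. Hence, by (2.5),
$$\iint_{\{y,y'\in Q_\rho,\ |y-y'|\le r/2\}}|V_p(v(y))-V_p(v(y'))|^2\le Cr^n\mathcal I(r)\le Cr^n(r/\rho)^{2s_1}I .$$
Take $s=s_1/2$, multiply by $r^{-n-2s}$ and sum over $r=2^{-j}\rho$. The pairs with $|y-y'|>\rho/2$ contribute at most $C\rho^{-2s}I$ to the seminorm, because $|V_p|^2\le\Phi$. ∎

## 4. Proof of Theorem 1

We need an $\varepsilon$-regularity lemma under our hypotheses. It follows from Proposition 5 by blow-up, as in [E]. Fix $0<\alpha<\gamma<\beta$, and put $\mathcal E(Q)=e(Q)+r^{2\gamma}$ for a cube of side $r$.

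**Lemma 7.** *Given $\Omega'\Subset\Omega$ and $M_0>0$, there are $\tau,\varepsilon_0\in(0,1)$ such that*
$$Q\subset\Omega',\quad|(v)_Q|\le M_0,\quad\mathcal E(Q)\le\varepsilon_0\quad\Longrightarrow\quad\mathcal E(\tau Q)\le\tau^{2\alpha}\mathcal E(Q).$$

*Proof.* Constants may now depend on $M_0$. Let $Q^{(j)}=Q_{r_j}(x_j)\subset\Omega'$ be any cubes whose means $A_j=(v)_{Q^{(j)}}$ satisfy $|A_j|\le M_0$ and for which $\lambda_j^2=\mathcal E(Q^{(j)})\to0$. We show that, along a subsequence,
$$\limsup_j\lambda_j^{-2}e(2^{-i}Q^{(j)})\le C_*4^{-i}\qquad\text{for all }i\ge0,\tag{4.1}$$
with $C_*$ independent of the sequence. The lemma then follows by contradiction, once $\tau=2^{-i}$ is fixed with $C_*\tau^2+\tau^{2\gamma}<\tau^{2\alpha}$.

*The limit equation.* On $Q_1=Q_1(0)$ put $w_j(y)=(v(x_j+r_jy)-A_j)/\lambda_j$. Then $\int\varphi_{A_j}(\lambda_jw_j)\le C\lambda_j^2$. For $t\ge1$ we have $\varphi_{A_j}(\lambda_jt)\ge c\lambda_j^2t^q$, where $q=\min\{2,p\}$. So $\|w_j\|_{L^q}\le C$. Pass to a subsequence with $w_j\rightharpoonup w$ in $L^q$, $x_j\to x_\infty$ and $A_j\to A_\infty$. Clearly $\mathcal Aw=0$.

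Let $H=\partial_z^2f(x_\infty,A_\infty)$, and let $g_j$ be the shifted integrand at $(x_j,A_j)$. The means $(\Phi(v))_{Q^{(j)}}$ are bounded. So the Euler–Lagrange equation and (F1) give, for $\phi\in C_c^\infty(Q_1,\mathbb U)$,
$$\int Dg_j(\lambda_jw_j)\cdot\mathcal B\phi=O(r_j^\beta)=o(\lambda_j).$$
For each $\delta>0$ and all large $j$,
$$|Dg_j(z)-Hz|\le\delta|z|+C_{\delta,f}\,\varphi_{A_j}(z).$$
This follows from continuity of $\partial_z^2f$ for small $z$, and from (2.3) otherwise. Dividing the previous identity by $\lambda_j$, and letting $j\to\infty$ and then $\delta\to0$, gives $\mathcal B^*(Hw)=0$.

*Ellipticity.* The second variation in (F3), tested with localized plane waves, gives $Hz\cdot z\ge c|z|^2$ for $z\in\operatorname{im}\mathcal B(\xi)$. Also $|H|\le C$. By (1.1), the equations $\mathcal A(\xi)z=0$ and $\mathcal B(\xi)^THz=0$ force $z=0$ when $\xi\neq0$. By compactness,
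$$|\xi|^{2k}\mathcal A(\xi)^T\mathcal A(\xi)+|\xi|^{2l}H\mathcal B(\xi)\mathcal B(\xi)^TH\ge c|\xi|^{2k+2l}\,\mathrm{Id}$$
uniformly over all such $H$. The field $w$ solves the constant coefficient elliptic system with this symbol. Hence it is smooth, and
$$\sup_{Q_{1/2}}(|w|+|Dw|)\le C\|w\|_{L^1(Q_1)}\le C .$$

*Decay.* Put $A_j'=A_j+\lambda_jw(0)$ and
$$a_i=\limsup_j\lambda_j^{-2}\big(\varphi_{A_j'}(v-A_j')\big)_{2^{-i}Q^{(j)}} .$$
Then $a_0\le C$. Weak convergence and the Arzelà–Ascoli theorem give $[w_j-w]_{2^{-i}Q_1}\to0$. Therefore
$$\limsup_j\lambda_j^{-1}[v-A_j']_{2^{-i}Q^{(j)}}\le[w-w(0)]_{2^{-i}Q_1}\le C2^{-i}.$$
Proposition 5 with $\varepsilon=1/8$ gives $a_{i+1}\le a_i/8+C4^{-i}$. Thus $a_i\le C4^{-i}$, and (2.4) gives (4.1). ∎

*Proof of Theorem 1.* Proposition 6 and the fractional Sobolev embedding give $V_p(v)\in W^{s,2}_{\rm loc}$ and $v\in L^{np/(n-2s)}_{\rm loc}$.

Call $x_0$ *good* if $e(Q_r(x_0))\to0$ and $(v)_{Q_r(x_0)}$ stays bounded as $r\to0$. Every point outside $\Sigma(v)$ is good.

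Conversely, let $x_0$ be good. There is $M_0$ such that, given $\varepsilon_1>0$, we can find a small $r$ with $|(v)_Q|\le M_0-1$ and $\mathcal E(Q)\le\varepsilon_1$ for all $Q=Q_r(x)$ with $x$ near $x_0$. As long as the means stay bounded by $M_0$, Lemma 7, (2.4) and Jensen's inequality give
$$\mathcal E(\tau^iQ)\le\tau^{2\alpha i}\varepsilon_1,\qquad\big(|v-(v)_{\tau^iQ}|\big)_{\tau^iQ}\le C\tau^{\alpha i}\sqrt{\varepsilon_1}.$$
The means then move by at most $C\tau^{-n}\sqrt{\varepsilon_1}/(1-\tau^\alpha)$ in total. This is less than $1$ for small $\varepsilon_1$, so by induction the estimates hold for all $i$. By Campanato's criterion, $v$ is $C^{0,\alpha}$ near $x_0$. Hence $\Omega\setminus\Sigma(v)$ is the set of good points, and $v$ is locally $C^{0,\alpha}$ there for every $\alpha<\beta$.

It remains to bound the dimension. On a cube $Q_\rho$ as in Proposition 6, the function
$$G(y)=\int_{Q_\rho}\frac{|V_p(v(y))-V_p(v(y'))|^2}{|y-y'|^{n+2s}}\,dy'$$
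is integrable. Let $n-2s<t<n$. For $\mathcal H^t$-a.e. $x\in Q_\rho$ we have $\int_{Q_r(x)}G=o(r^t)$ [EG, §2.4.3]. At such a point, (2.5) gives $e(Q_r(x))=o(r^{t-n+2s})$. By (2.5) again, the means of $V_p(v)$ on $Q_r(x)$ converge, and those of $|V_p(v)|^2$ stay bounded. So $x$ is good. Therefore $\mathcal H^t(\Sigma(v))=0$ for every $t>n-2s$. ∎

## 5. A map that is singular on a Cantor set

The notation from here on is independent of Sections 2–4. Identify $\mathbb R^2$ with $\mathbb C$, and let $D_r$ be the open disc of radius $r$ about $0$. Fix $d_0\in(0,2)$.

### The Cantor set

Take a large integer $m$ and put $\lambda=m^{-1/d_0}<1/5$. Since $m\lambda^2\to0$ as $m\to\infty$, we can choose $a_1,\dots,a_m\in D_1$ at mutual distances greater than $10\lambda$. Put $S_j(y)=a_j+\lambda y$. The discs $S_j(\overline D_5)$ are disjoint and lie in $D_2$.

For a word $\omega=j_1\dots j_N$, possibly empty, put $|\omega|=N$ and $S_\omega=S_{j_1}\circ\dots\circ S_{j_N}$. The self-similar Cantor set
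$$E=\bigcap_N\bigcup_{|\omega|=N}S_\omega(\overline D_5)$$
has Hausdorff dimension $\log m/\log(1/\lambda)=d_0$ [H]. Define the open sets
$$T=D_5\setminus\bigcup_jS_j(\overline D_2),\qquad T_\omega=S_\omega(T).$$
They cover $D_5\setminus E$: given $x$, take the longest $\omega$ with $x\in S_\omega(D_5)$. They also have the following property.

**(T)** *If $\omega\ne\omega'$ and $T_\omega$ meets $T_{\omega'}$, then one word is the other with one letter appended.*

Indeed, if neither word begins with the other, then $S_\omega(D_5)$ and $S_{\omega'}(D_5)$ are disjoint. If $\omega'=\omega ij\cdots$, then $T_{\omega'}\subset S_{\omega i}(D_2)$, which misses $T_\omega$.

### Three building blocks

**A field whose copies have constant total divergence.** Take $b\in C_c^\infty(D_4,\mathbb R^2)$ with $b(y)=y$ on $D_3$. Take divergence-free fields $Y_j\in C_c^\infty(S_j(D_4),\mathbb R^2)$ with $Y_j=a_j$ on $S_j(D_3)$; rotated gradients of cut-off linear functions will do. The field
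$$\xi=b-\sum_j\big(\lambda\,b\circ S_j^{-1}+Y_j\big)$$
vanishes on each $S_j(D_3)$, so $\xi\in C_c^\infty(T,\mathbb R^2)$. Since $\operatorname{div}\xi=\operatorname{div}b-\sum_j(\operatorname{div}b)\circ S_j^{-1}$, telescoping gives
$$\sum_\omega(\operatorname{div}\xi)(S_\omega^{-1}x)=2\qquad(x\in D_3\setminus E).\tag{5.1}$$

Consider the triangular lattice with points $\kappa(k_1+k_2e^{\mathrm i\pi/3})$, $k_1,k_2\in\mathbb Z$, coloured by $k_1-k_2$ modulo $3$. Points of the same colour are at least $\sqrt3\kappa$ apart. The open discs of radius $0.6\kappa$ about all lattice points cover the plane.

For $i=0,1,2$, let $P_i$ be the set of points of colour $i$ within distance $\kappa$ of $\operatorname{spt}\xi$. Let $O$ be the union of the open discs of radius $\kappa$ about the points of $P_0\cup P_1\cup P_2$. Fix $\kappa$ so small that $O\Subset T$. A partition of unity gives $\xi=\xi_0+\xi_1+\xi_2$, with $\xi_i$ smooth and supported in the discs of radius $0.6\kappa$ about $P_i$.

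**Maps that collapse discs.** Let $\rho$ be smooth and nonincreasing, with $\rho=1$ on $[0,0.6]$ and $\rho=0$ on $[0.8,\infty)$. Put
$$\eta_i(y)=-\sum_{z\in P_i}\rho(|y-z|/\kappa)\,(y-z).$$
The summands have disjoint supports in $O$. At $r=|y-z|/\kappa\le0.8$, the matrix $I+D\eta_i$ has eigenvalues $1-\rho(r)$ and $1-\rho(r)-r\rho'(r)$. Hence
$$\det(I+D\eta_i)\ge0\ \text{ everywhere},\qquad I+D\eta_i=0\ \text{ on }\operatorname{spt}\xi_i.\tag{5.2}$$

**A map that records position.** Take $\chi\in C_c^\infty(T)$ equal to $1$ on $O$. For $t\in\mathbb R$ put
$$\gamma(y,t)=\chi(y)\,(y^2/2,\ ty)\in\mathbb C^2 .$$
Call a real $2\times2$ matrix *conformal* if it represents multiplication by a complex number. For $y\in O$, the two blocks of $D_y\gamma$ are the conformal matrices representing $y$ and $t$.

### The map

We encode each word by a real number:
$$t_\emptyset=0,\qquad t_{\omega j}=j+\frac{t_\omega}{4m}.$$
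By induction, $0\le t_\omega\le2m$ and $t_{\omega j}\in[j,j+\frac12]$. Put
$$\psi(y,t)=\big(\xi_0(y),\xi_1(y),\xi_2(y),\eta_0(y),\eta_1(y),\eta_2(y),\gamma(y,t)\big)\in\mathbb R^{16},$$
and let $\iota(x)=(0,0,0,x,x,x,0)$ in the same coordinates. Define $u=(u^0,u^1):\mathbb R^2\to\mathbb R^{32}$ by
$$u^\sigma(x)=\iota(x)+\sum_{|\omega|\equiv\sigma\ (\mathrm{mod}\ 2)}\lambda^{|\omega|}\,\psi(S_\omega^{-1}x,t_\omega).$$
By (T), the terms of each sum have disjoint supports. Their gradients are uniformly bounded, and the sums converge uniformly. So $u$ is Lipschitz. It is smooth off $E$, where the sums are locally finite.

Let $\Omega_2=S_1(D_2)$. This disc misses $T_\emptyset$, and $E\cap\Omega_2=S_1(E)$ is compact. Define the compact set
$$K=\overline{Du(\Omega_2\setminus E)}\subset\mathbb R^{32\times2}.$$

Let $c=(\sigma,i)$ range over $\{0,1\}\times\{0,1,2\}$. For $Z\in\mathbb R^{32\times2}$, let $X_c(Z),H_c(Z)\in\mathbb R^{2\times2}$ and $G_c(Z)\in\mathbb R^{4\times2}$ be the blocks in the positions of $\xi_i$, $\eta_i$ and $\gamma$ within $u^\sigma$. They are linear functions of $Z$.

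**Lemma 8.** *In $\Omega_2$ we have $\Sigma(Du)=S_1(E)$. There are smooth maps $\Psi_c:\mathbb R^{4\times2}\to\mathbb R^{32\times2}$ such that every $Z\in K$ satisfies the following.*

- **(K1)** $\sum_c\operatorname{tr}X_c(Z)=2$.
- **(K2)** *For each $c$, $\det H_c(Z)\ge0$. If $X_c(Z)\ne0$, then $H_c(Z)=0$.*
- **(K3)** *If $H_c(Z)\ne I$, then both blocks of $G_c(Z)$ are conformal and $Z=\Psi_c(G_c(Z))$.*

*Proof.* Choose $i$ with $P_i\ne\emptyset$. Every neighbourhood of a point of $E$ contains some $T_\omega$ with $|\omega|$ even. There $H_{(0,i)}(Du)$ takes each of the values $0$ and $I$ on a nonempty open set. This identifies the singular set.

Each of (K1)–(K3) defines a closed set of matrices, so we may assume $Z=Du(x)$ with $x\in\Omega_2\setminus E$. Then (K1) is (5.1), and (K2) follows from (5.2) and (T).

For (K3), let $c=(\sigma,i)$ and $H_c(Z)\ne I$. Then $x=S_\omega y$ with $|\omega|\equiv\sigma$ and $y\in O$. The word $\omega$ is nonempty because $\Omega_2$ misses $T_\emptyset$. The blocks of $G_c(Z)$ are conformal, and $y$ and $t=t_\omega$ are fixed linear functions of $G_c(Z)$.

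Choose smooth functions $a:\mathbb R\to\mathbb C$ and $\pi:\mathbb R\to\mathbb R$ with $a(t)=a_j$ and $\pi(t)=4m(t-j)$ on $[j,j+\frac12]$, for $j=1,\dots,m$. By (T), only $\omega$, its parent and its children contribute at $x$. Thus
$$Du^\sigma(x)=D\iota+D_y\psi(y,t),$$
$$Du^{1-\sigma}(x)=D\iota+(D_y\psi)\big(a(t)+\lambda y,\pi(t)\big)+\sum_{j=1}^m(D_y\psi)\Big(S_j^{-1}y,\ j+\frac t{4m}\Big).$$
The right sides are smooth functions of $(y,t)\in\mathbb C\times\mathbb R$ that do not depend on $\omega$. They define $\Psi_c$. ∎

## 6. The polyconvex integrand

We now prove Theorem 2 for $p=2$, with $d_0=d-(n-2)$.

For $Z\in\mathbb R^{32\times2}$, let $\mathbf M(Z)$ list the entries and the $2\times2$ minors of $Z$. For $G\in\mathbb R^{4\times2}$, let $J(G)$ be the sum of the determinants of its two blocks. Then $|G|^2\ge2J(G)$, with equality exactly when both blocks are conformal.

### Step 1. If $\mathbf M(Z)\in\operatorname{conv}\mathbf M(K)$, then $Z\in K$

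Write $\mathbf M(Z)=\int\mathbf M\,d\mu$, where $\mu$ is a finitely supported probability measure on $K$. The affine relation (K1) holds for $Z$. So some $X_c(Z)$ has a nonzero row.

By (K2), every minor formed from a row of $X_c$ and a row of $H_c$ vanishes on $K$, and hence at $Z$. Both rows of $H_c(Z)$ are therefore parallel to that nonzero row. It follows that
$$\int\det H_c\,d\mu=\det H_c(Z)=0 .$$
Since $\det H_c\ge0$ on $K$, we get $\det H_c=0$ on $\operatorname{spt}\mu$. So (K3) applies at every point of $\operatorname{spt}\mu$.

The blocks of $G_c$ are thus conformal on $\operatorname{spt}\mu$, and so are those of the mean $G_c(Z)$. Hence
$$\int|G_c|^2d\mu=2\int J(G_c)\,d\mu=2J(G_c(Z))=|G_c(Z)|^2 .$$
So $G_c$ is constant on $\operatorname{spt}\mu$. By (K3), $\mu$ is a Dirac mass, and $Z\in K$.

### Step 2. The integrand near $K$

Let $K_c=K\cap\{X_c\ne0\}$. These sets cover $K$ by (K1). On $K_c$ we have $H_c=0$, so (K3) applies there. Fix $\Lambda>(\operatorname{diam}K)^2$ and put
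$$q_c=J(G_c)+\Lambda\det H_c .$$
This is a linear combination of $2\times2$ minors. We claim that
$$q_c(Z-A)>0\qquad(A\in K_c,\ Z\in K,\ Z\ne A).\tag{6.1}$$
Indeed, $q_c(Z-A)=J(G_c(Z-A))+\Lambda\det H_c(Z)$. If $H_c(Z)=I$, this is positive by the choice of $\Lambda$. Otherwise (K3) shows that $G_c(Z-A)$ is nonzero with conformal blocks. Then the first term is positive and the second is nonnegative.

Define
$$p_c(Z)=|G_c(Z)|^2-2J(G_c(Z))+|Z-\Psi_c(G_c(Z))|^2+\Lambda|H_c(Z)|^2,$$
$$f_0=\sum_c|X_c|^2p_c,\qquad q_A=2\sum_c|X_c(A)|^2q_c .$$
Each $p_c$ is smooth, nonnegative, and zero on $K_c$. So $f_0\ge0$, and both $f_0$ and $Df_0$ vanish on $K$.

For $A\in K_c$ and $W\ne0$,
$$\begin{aligned}\tfrac12D^2p_c(A)[W,W]+2q_c(W)={}&|G_c(W)|^2+\big|W-D\Psi_c(G_c(A))\,G_c(W)\big|^2\\&+\Lambda\big(|H_c(W)|^2+2\det H_c(W)\big)>0 .\end{aligned}$$
At $A\in K$, each summand $|X_c|^2p_c$ has a minimum, so its Hessian is nonnegative. If $A\in K_c$, this Hessian equals $|X_c(A)|^2D^2p_c(A)$. Therefore
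$$\tfrac12D^2f_0(A)[W,W]+q_A(W)>0\qquad(A\in K,\ W\ne0).\tag{6.2}$$

There are now a compact neighbourhood $U$ of $K$ and $\varepsilon\in(0,\frac12)$ such that
$$f_0(Z)-f_0(A)-Df_0(A)\cdot(Z-A)+q_A(Z-A)\ge2\varepsilon|Z-A|^2\qquad(A,Z\in U).\tag{6.3}$$
If not, there are $A_j\ne Z_j$, converging to $A,Z\in K$, for which the left side divided by $|Z_j-A_j|^2$ has nonpositive upper limit. If $A\ne Z$, this contradicts (6.1). If $A=Z$, it contradicts (6.2) by Taylor's formula.

### Step 3. Global extension

Put
$$F_1(Z)=\max_{A\in U}\big\{f_0(A)+Df_0(A)\cdot(Z-A)-q_A(Z-A)+2\varepsilon|Z-A|^2\big\}.$$
Each function in braces is $2\varepsilon|Z|^2$ plus an affine function of $\mathbf M(Z)$. So $F_1-2\varepsilon|Z|^2$ is polyconvex. By (6.3), $F_1=f_0$ on $U$.

The function $P(Z)=\operatorname{dist}(\mathbf M(Z),\operatorname{conv}\mathbf M(K))$ is polyconvex and tends to infinity with $|Z|$. By Step 1 it vanishes exactly on $K$. So $P\ge2\delta_0$ outside $U$ for some $\delta_0>0$. For large $\Lambda_1$, the function
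$$F_2(Z)=2\varepsilon|Z|^2+\Lambda_1(P(Z)-\delta_0)$$
is negative on $K$ and positive outside $U$. Both $F_1$ and $F_2$ grow at most quadratically.

Now write $Z=(Z',Z'')\in\mathbb R^{32\times n}$, where $Z'$ consists of the first two columns, and identify $K$ with $K\times\{0\}$. Take $R_0>\max_K|Z|$ and a large $\Lambda_2\ge1$, and put
$$F(Z)=\max\big\{F_1(Z')+|Z''|^2,\ F_2(Z')+|Z''|^2,\ \Lambda_2(|Z|^2-R_0^2)\big\}.$$
Then $F\ge0$, and $F-2\varepsilon|Z|^2$ is polyconvex. On an open neighbourhood $U'$ of $K$, $F$ equals the smooth function $f_0(Z')+|Z''|^2$. Outside a compact set it equals $\Lambda_2(|Z|^2-R_0^2)$.

### Step 4. Smoothing

Let $F^\delta$ be the convolution of $F$ with a nonnegative radial mollifier at scale $\delta$. The minors of a translate of $Z$ are affine functions of the minors of $Z$. Hence $F^\delta-2\varepsilon|Z|^2$ is polyconvex.

Take $\zeta\in C_c^\infty(U',[0,1])$ equal to $1$ on $K$, and set
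$$f=F^\delta+\zeta\,(F-F^\delta).$$
Then $f$ is smooth, nonnegative, and zero on $K$. As $\delta\to0$, $\zeta(F-F^\delta)\to0$ in $C^2$. So $\varepsilon|Z|^2+\zeta(F-F^\delta)$ is convex for small $\delta$, and $f-\varepsilon|Z|^2$ is polyconvex.

Divide by $\Lambda_2$ and rename $\varepsilon$. We obtain
$$f(Z)=|Z|^2-c_0+h(Z),\qquad h\in C_c^\infty,\qquad f-\varepsilon|Z|^2\ \text{polyconvex},\tag{6.4}$$
with $c_0\in\mathbb R$ and $0<\varepsilon<1$. This $f$ satisfies (F1)–(F3) with $p=2$.

Regard $u$ as a map on $\Omega=\Omega_2\times(0,1)^{n-2}$. Since $E$ is a null set, $Du\in K$ a.e., so $f(Du)=0$ a.e. By Lemma 8 the singular set is $S_1(E)\times(0,1)^{n-2}$, which has dimension $d$. This proves Theorem 2 for $p=2$. ∎

## 7. Other exponents and the proof of Theorem 3

We use Lipschitz truncation to produce a quasiconvex function of linear growth, an idea due to Zhang [Z].

Let $\Theta_1$ be smooth, convex and radial, equal to $|Z|^2$ for $|Z|\le2$, and affine in $|Z|$ for $|Z|\ge3$. Put $\Theta(Z)=R^2\Theta_1(Z/R)$.

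**Lemma 9.** *With $h,\varepsilon,c_0$ as in (6.4), the function $g=(1-\varepsilon/2)\Theta-c_0+h$ is quasiconvex for large $R$.*

*Proof.* Assume $\operatorname{spt}h\subset\{|Z|\le R/2\}$. Put $\Theta_A(Z)=\Theta(A+Z)-\Theta(A)-D\Theta(A)\cdot Z\ge0$.

Suppose first that $|A|>R$. If $A+Z\in\operatorname{spt}h$, the segment from $A$ to $A+Z$ ends with a piece of length $R/2$ on which $D^2\Theta=2\,\mathrm{Id}$. So $\Theta_A(Z)\ge R^2/4$. If $R^2\ge8\sup|h|$, it follows that $g$ lies above its tangent plane at $A$. Hence $g$ is quasiconvex at $A$.

Suppose now that $|A|\le R$. Then $\Theta_A(Z)=|Z|^2$ for $|Z|\le R$, and by convexity $\Theta_A(Z)\ge|Z|\min\{|Z|,R\}$ for all $Z$.

Let $B$ be a ball, $\phi\in C_c^\infty(B,\mathbb R^{32})$ and $1\le t\le R$. Let $O_t$ be the set where the maximal function of $|D\phi|$ exceeds $t$. Lipschitz truncation [DMS] gives $\phi_t\in W_0^{1,\infty}(B,\mathbb R^{32})$ with $|D\phi_t|\le Ct$ and $D\phi_t=D\phi$ a.e. outside $O_t$. We have $|D\phi|\le t$ outside $O_t$, and the weak type estimate gives
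$$t|O_t|\le C\int_{\{|D\phi|>t/2\}}|D\phi| .$$

By (6.4), $(1-\varepsilon)|Z|^2+h$ is quasiconvex. Testing with $\phi_t$ gives
$$\begin{aligned}\int_B[h(A+D\phi)-h(A)]&\ge-(1-\varepsilon)\int_B|D\phi_t|^2-2\sup|h|\,|O_t|\\&\ge-(1-\varepsilon)\int_B\Theta_A(D\phi)-Ct^2|O_t|,\end{aligned}$$
with $C$ independent of $R$. Average over $t\in[1,R]$ with respect to $dt/(t\log R)$. By Fubini's theorem,
$$\int_1^Rt|O_t|\,dt\le C\int_B|D\phi|\min\{|D\phi|,R\}\le C\int_B\Theta_A(D\phi).$$
Hence
$$\int_B[h(A+D\phi)-h(A)]\ge-\Big(1-\varepsilon+\frac C{\log R}\Big)\int_B\Theta_A(D\phi).$$
It suffices to take $C/\log R\le\varepsilon/2$. ∎

The function $g$ is smooth and globally Lipschitz, and $|D^2g(Z)|\le C\langle Z\rangle^{-1}$.

*Proof of Theorem 2 for general $p$.* Choose a smooth profile $\theta$ on $[0,\infty)$ with $\theta(0)=\theta'(0)=0$ and $\theta''>0$, such that $\theta''=2$ on $[0,R]$ and $\theta''(t)=2t^{p-2}$ for large $t$. The Hessian of $\theta(|Z|)$ is comparable to $\langle Z\rangle^{p-2}\mathrm{Id}$. By Lemma 9,
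$$f_p(Z)=\tfrac\varepsilon2\,\theta(|Z|)+g(Z)$$
satisfies (F1)–(F3). It equals $f$ for $|Z|\le R$, and it is radial and increasing for $|Z|\ge R$. Taking $R>\max_K|Z|$, we get $f_p\ge0$ and $f_p=0$ on $K$. So the same map $u$ works. ∎

*Proof of Theorem 3.* It suffices to treat $n=2$. For larger $n$, add $|Z''|^2$ to the integrand and let the map be independent of the other variables.

Let $\Omega$ be the unit disc. Choose discs $B_j\Subset\Omega$ with disjoint closures that accumulate only at $\partial\Omega$. Apply the preceding proof with $p=2$, $\theta(t)=t^2$ and $d=2-1/j$. After multiplying the integrand by a constant and rescaling the domain, we obtain:

- smooth, globally Lipschitz, quasiconvex functions $g_j$ with $f_j(Z)=|Z|^2+g_j(Z)\ge0$;
- Lipschitz maps $u_j$ on $B_j$ with $f_j(Du_j)=0$ a.e., smooth outside a compact singular set $\Sigma_j\subset B_j$ of dimension $2-1/j$.

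Take $\chi_j,\tilde\chi_j\in C_c^\infty(B_j,[0,1])$ with $\chi_j=1$ near $\Sigma_j$ and $\tilde\chi_j=1$ near $\operatorname{spt}\chi_j$. For $\delta_j\in(0,1)$, put
$$u=\sum_j\delta_j\tilde\chi_ju_j,\qquad f(x,Z)=\sum_j\chi_j(x)\,\delta_j^2f_j(Z/\delta_j)+\Big(1-\sum_j\chi_j(x)\Big)|Z-Du(x)|^2 .$$
Then $f$ is smooth and nonnegative, and $f(x,Du)=0$ a.e. Outside the discs $B_j$ we have $f=|Z|^2$. On $B_j$,
$$f(x,Z)-|Z|^2=\chi_j\,\delta_j^2g_j(Z/\delta_j)+(1-\chi_j)\big(|Du|^2-2Du\cdot Z\big).$$
The right side is quasiconvex in $Z$, so (F3) holds with $\ell=1$.

On $B_j$ we also have
$$|Du|+|\partial_x\partial_Zf|\le C_j\delta_j,\qquad\big|f-|Z|^2\big|\le C_j\delta_j\langle Z\rangle,$$
with $C_j$ independent of $\delta_j$. Choose $\delta_j$ with $C_j\delta_j\le1$. Then $u$ is Lipschitz and (F1) holds with $\beta=1$. Finally, $\Sigma(Du)=\bigcup_j\Sigma_j$ has Hausdorff dimension $2$. ∎
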